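\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{col}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Aliasing and stable sampling on Cayley graphs]
{Aliasing and stable sampling in Paley-Wiener spaces on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cayley graph, Paley-Wiener space, Plancherel-Polya, Poincare and
Nikolskii inequalities, generalized Hamming weights, entropy.}
\subjclass{42C15, 43A46, 05C50, 94A20}

\begin{abstract}
A local-to-global sampling theorem is proved for all Cayley graphs of finite
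abelian groups of bounded exponent. An expansion condition on the subgroups of
bounded index implies that the $L_{p}$ and $L_{2}$ norms are equivalent on a
Paley-Wiener space, with a constant independent of the size and the degree of
the graph. Consequently every set of vertices of density close to one is a
stable sampling set, and every set of small density satisfies a Poincare
inequality. The proof is an entropy argument which turns list decoding into a
product estimate. The theorem applies to almost all Cayley graphs of
$\mathbb{Z}_{2}^{m}$ with slightly more than $m$ generators, in a band which is
an arbitrarily large multiple of the spectral gap and whose dimension is a
power of the number of vertices.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The aim of this paper is to find out when a bandlimited function on a graph can
be recovered after an \textit{arbitrary} small proportion of its values has
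been lost. We show that on abelian Cayley graphs of bounded exponent this
follows from a condition on subgroups of bounded index.

In classical sampling theory the basic obstruction to recovery is aliasing. The
indicator function of a subgroup has its Fourier transform supported on the
annihilator, so it can be sparse in space and in frequency at once \cite{DS}.
Small sets which are not subgroups are much more numerous, and they are harder
to control.

A sampling theory on graphs was founded by Pesenson \cite{P}. Let $G$ be a
finite connected graph with vertex set $V$ and normalized Laplace operator
$\LL$. The Paley-Wiener space $PW_{\omega}(G)$ is the span of the eigenfunctions
of $\LL$ with eigenvalues at most $\omega$. We write $L_{2}(S)$ for the
functions supported in $S\subset V$, and $\|\cdot\|$ for the norm of
$\ell_{2}(V)$. A set $S$ is a \textit{$\Lambda$-set} if it satisfies the
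Poincare inequality
$$
\|\varphi\|\leq\Lambda\|\LL\varphi\|,\qquad \varphi\in L_{2}(S).
$$
It is shown in \cite{P} that $V\setminus S$ is then a uniqueness set for
$PW_{\omega}(G)$ whenever $\omega<1/\Lambda$. The $\Lambda$-sets exhibited there
have a prescribed shape, typically a union of separated finite pieces. Here we
obtain Poincare inequalities for all sets of small density at once.

The following is a summary of the notions and results. Let $\Gamma$ be a finite
abelian group of exponent dividing $q$, which means that $qx=0$ for all
$x\in\Gamma$. Let $\Sigma=-\Sigma\subset\Gamma\setminus\{0\}$ be a generating
set and $d=|\Sigma|$. The Cayley graph $G=G(\Gamma,\Sigma)$ has $V=\Gamma$ and
$$
\LL f(x)=f(x)-\frac{1}{d}\sum_{s\in\Sigma}f(x+s).
$$
Besides $\|\cdot\|$ we use the normalized norms
$\|f\|_{p}=\big(|V|^{-1}\sum_{x}|f(x)|^{p}\big)^{1/p}$. Logarithms are to base
$2$.

\begin{defn}
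For a subgroup $H\subset\Gamma$ with indicator function $1_{H}$ put
$$
e(H)=\frac{\langle\LL 1_{H},1_{H}\rangle}{\|1_{H}\|^{2}}
=\frac{|\Sigma\setminus H|}{d}.
$$
For an integer $j\geq1$ with $2^{j}\leq|\Gamma|$, the \textit{aliasing constant}
$e_{j}(G)$ is the minimum of $e(H)$ over all subgroups of index at least
$2^{j}$.
\end{defn}

Since $e(H)$ decreases when $H$ grows, only subgroups of index at most $q2^{j}$
have to be examined. For $q=2$ the numbers $d\,e_{j}(G)$ are the generalized
Hamming weights \cite{W} of the linear code whose generator matrix has the
elements of $\Sigma$ as columns.

Our main result is a Nikolskii inequality.

\begin{thm}\label{main}
For all $q\geq2$, $C\geq1$ and $2\leq p<\infty$ there is an integer $j_{0}$ with
the following property. For every $j\geq j_{0}$ there is a constant
$K=K(q,C,p,j)$ such that, if $G$ is a Cayley graph of an abelian group of
exponent dividing $q$ with at least $2^{j}$ elements, and
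\begin{equation}\label{band}
0<\omega\leq C\,\frac{e_{j}(G)}{j},
\end{equation}
then
\begin{equation}\label{nik}
\|f\|_{p}\leq K\|f\|_{2},\qquad f\in PW_{\omega}(G).
\end{equation}
\end{thm}

Neither $j_{0}$ nor $K$ depends on the size or the degree of the graph. The
point of the theorem is that $C$ is arbitrary. For small $C$ the condition
(\ref{band}) forces the dimension of $PW_{\omega}(G)$ to be bounded, and there
is nothing to prove. For large $C$ this dimension can be a power of $|V|$.

The next theorem gives the consequences for sampling.

\begin{thm}\label{samp}
Assume (\ref{band}) with $j\geq j_{0}$, where $j_{0}$ and $K$ correspond to
$p=4$, and let $0<\eta<1/2$. Let $S\subset V$ be any set with
$|S|\leq\eta^{2}K^{-4}|V|$, and let $U=V\setminus S$. Then the following hold.
\begin{enumerate}
\item Every $f\in PW_{\omega}(G)$ satisfies the Plancherel-Polya inequalities
$$
(1-\eta)\|f\|^{2}\leq\sum_{u\in U}|f(u)|^{2}\leq\|f\|^{2}.
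$$
\item $\langle\LL\varphi,\varphi\rangle\geq(1-\eta)\,\omega\|\varphi\|^{2}$ for
all $\varphi\in L_{2}(S)$. In particular $S$ is a $\Lambda$-set with
$\Lambda^{-1}=(1-\eta)\omega$.
\item There is a frame $\{\Theta_{u}\}_{u\in U}$ in $PW_{\omega}(G)$ such that
$f=\sum_{u\in U}f(u)\Theta_{u}$ for all $f\in PW_{\omega}(G)$.
\item If $f\in PW_{\omega}(G)$ and $g$ is any function which agrees with $f$ on
$U$, then $f$ is the unique element of $PW_{\omega}(G)$ nearest to $g$ in the
norm $\|\cdot\|_{1}$.
\end{enumerate}
\end{thm}

The recovery in (4) does not require the knowledge of $S$. It is a graph version
of Logan's phenomenon, see \cite{DS}.

\begin{exmp}
For the cube $\mathbb{Z}_{2}^{m}$ with the standard generators, $e_{j}=j/m$. The
band (\ref{band}) consists of the polynomials of degree at most $C/2$, and
Theorem \ref{main} is the qualitative form of Bonami's inequality \cite{Bon}.
The dimension of this band is polylogarithmic in $|V|$.
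\end{exmp}

\begin{exmp}
The spectral gap cannot replace the aliasing constants. Let
$\Gamma=(\mathbb{Z}_{2}^{m})^{n}$, and let $\Sigma$ consist of the nonzero
elements of the $n$ factors. The first positive eigenvalue is about $1/n$. Its
eigenspace, together with the constants, contains the indicator function of
$\{x_{1}=0\}$, a set of density $2^{-m}$. Here $e_{j}=1/n$ for all $j\leq m$.
\end{exmp}

Adding a small proportion of random generators to the cube changes the picture
completely. Let $\lambda_{1}(G)$ be the first positive eigenvalue of $\LL$.

\begin{thm}\label{rand}
For all $C\geq1$ and $2\leq p<\infty$ there are $r_{0}>0$ and $K$ with the
following property. Fix $0<r<r_{0}$, and let $G$ be the Cayley graph of
$\mathbb{Z}_{2}^{m}$ with $n=\lceil m/(1-r)\rceil$ independent uniformly
distributed generators. With probability tending to one as $m\to\infty$:
\begin{enumerate}
\item $G$ is simple and connected, and $2\kappa<\lambda_{1}(G)\leq4\kappa$,
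where $\kappa>0$ depends only on $r$ and tends to zero with $r$;
\item $\dim PW_{4\kappa}(G)\geq|V|^{r/5}$;
\item the inequality (\ref{nik}) holds for $\omega=C\lambda_{1}(G)$.
\end{enumerate}
\end{thm}

Thus, by (3) with $p=4$, in a typical graph of this kind all sufficiently small
sets obey a Poincare inequality which is better than the spectral gap by an
arbitrarily large factor.

In \cite{P} Poincare inequalities are also used to count eigenvalues. One may
ask how many small eigenvalues a graph can have if all of its small sets have
Poincare constant close to one. This is the question of Arora, Barak and Steurer
\cite{ABS} on small-set expanders. They proved that the number of eigenvalues
below $\varepsilon$ is then at most $|V|^{O(\varepsilon)}$. The Reed-Muller
graphs of \cite{BGHMRS} have $\exp((\log|V|)^{\alpha})$ such eigenvalues, with
$\alpha=\alpha(\varepsilon)<1$. Theorem \ref{rand} implies that a power of $|V|$
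is attained, together with the stronger property (\ref{nik}).

\begin{col}\label{count}
For all $0<\varepsilon<1/2$ and $4\leq p<\infty$ there are $c,\delta,K>0$ and
arbitrarily large connected simple Cayley graphs $G$ of polylogarithmic degree
such that $\dim PW_{\varepsilon}(G)\geq|V|^{c}$, the inequality (\ref{nik})
holds on $PW_{1-\varepsilon}(G)$, and
$$
\langle\LL\varphi,\varphi\rangle\geq(1-2\varepsilon)\|\varphi\|^{2},
\qquad\varphi\in L_{2}(S),\quad|S|\leq\delta|V|.
$$
\end{col}

Let us compare these results with earlier work. The passage from an inequality
like (\ref{nik}) to the expansion of small sets goes back to \cite{KKL}. In
\cite{BGHMRS} and \cite{GVZ} the inequality is inherited from the cube, because
all low frequencies are short sums of characters from a set without short
linear dependencies. This requires a locally testable code. No such structure
is assumed here.

Bourgain \cite{Bou} and Talagrand \cite{T} proved inequalities of the type
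(\ref{nik}) for sets of characters chosen independently at random. The low
frequencies in Theorem \ref{rand} are exponentially numerous and are determined
by only $mn$ random bits, so those theorems do not apply. The inverse theorems
of \cite{KMS} and \cite{KLLM} describe the small non-expanding sets of
particular families of graphs, whereas Theorem \ref{main} allows an arbitrary
generating set.

Discrete Brascamp-Lieb inequalities can be tested on subgroups \cite{Chr}, a
fact applied to codes in \cite{BCDZ}. That principle uses subgroups of every
size. A bound $e(H)\geq\kappa\log[\Gamma:H]$ for all $H$ forces
$\kappa\leq1/\log|V|$, while in Theorem \ref{rand} the slope $\kappa$ is a
constant. It is therefore essential that only bounded indices appear in Theorem
\ref{main}.

\begin{rem}
Some condition on subgroups is necessary. If (\ref{nik}) holds with $p=4$, then
the proof of Theorem \ref{samp}(2), applied to $\varphi=1_{H}$, gives
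$\omega\leq2e_{j}(G)$ as soon as $2^{j}\geq4K^{4}$. We do not know whether
(\ref{band}) can be relaxed to $\omega\leq c\,e_{j}(G)$ with $c$ independent of
$j$. The constants which our proof produces are very large, and the exponent in
Corollary \ref{count} is far below the upper bound $O(\varepsilon)$.
\end{rem}

\section{Paley-Wiener spaces on abelian Cayley graphs}

We denote characters of $\Gamma$ by $a,b,c$ and write the dual group
multiplicatively. The characters form an orthonormal basis for the norm
$\|\cdot\|_{2}$, and
$$
\LL a=\lambda_{a}a,\qquad
\lambda_{a}=\frac1d\sum_{s\in\Sigma}\big(1-\operatorname{Re}a(s)\big).
$$
The \textit{support} of a character is the set
$$
\bar a=\{s\in\Sigma:\ a(s)\neq1\}.
$$
It is empty only for the trivial character, and
\begin{equation}\label{tri}
a=bc\quad\Longrightarrow\quad\bar a\subset\bar b\cup\bar c .
\end{equation}
If $a(s)\neq1$, then $1-\operatorname{Re}a(s)\geq2\sin^{2}(\pi/q)\geq8/q^{2}$.
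Hence
\begin{equation}\label{weight}
|\bar a|\leq q^{2}d\,\lambda_{a}/8 .
\end{equation}
For $q=2$ one has exactly $\lambda_{a}=2|\bar a|/d$. For a real number $w\geq1$
put
$$
\FF_{w}=\{a:\ |\bar a|\leq w\}.
$$

\begin{defn}
The set $\FF_{w}$ is \textit{$(\delta,Q,L)$-sparse} if for every
$R\subset\Sigma$ with $|R|\leq Qw$ there are at most $L$ characters
$a\in\FF_{w}$ with $|\bar a\setminus R|\leq\delta w$.
\end{defn}

In the language of codes this is list decoding from $Qw$ erasures and $\delta w$
errors. The aliasing constants enter only through the next lemma.

\begin{lem}\label{sparse}
If $(Q+j\delta)w<d\,e_{j}(G)$, then $\FF_{w}$ is $(\delta,Q,q^{j-1})$-sparse.
\end{lem}

\begin{proof}
Suppose that for some $R$ with $|R|\leq Qw$ more than $q^{j-1}$ characters
satisfy $|\bar a\setminus R|\leq\delta w$. A group generated by $j-1$ characters
has at most $q^{j-1}$ elements. So we can choose $a_{1},\dots,a_{j}$ among these
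characters, each outside the group generated by the preceding ones. They
generate a group of order at least $2^{j}$, and its annihilator $H\subset\Gamma$
has index at least $2^{j}$. But
$\Sigma\setminus H=\bar a_{1}\cup\dots\cup\bar a_{j}$ has at most $Qw+j\delta w$
elements, which contradicts the definition of $e_{j}(G)$.
\end{proof}

\section{A product inequality for sparse sets of characters}

This section contains the main step.

\begin{thm}\label{prod}
For every $0<\delta\leq1$ there are constants $Q=Q(\delta)$ and
$K_{0}=K_{0}(\delta)$ with the following property. If $w\geq1$ and $\FF_{w}$ is
$(\delta,Q,L)$-sparse, then for all nonnegative functions $F_{1},F_{2},F_{3}$ on
$\FF_{w}$
\begin{equation}\label{trilin}
\sum_{a=bc}F_{1}(a)F_{2}(b)F_{3}(c)\leq
K_{0}L\,\|F_{1}\|_{\ell_{2}}\|F_{2}\|_{\ell_{2}}\|F_{3}\|_{\ell_{2}},
\end{equation}
where the sum is over triples of elements of $\FF_{w}$.
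\end{thm}

We write $\HH$ for Shannon entropy and $\II$ for mutual information. As in
\cite{CC}, the inequality will be reduced to a statement about entropy, namely
$$
\HH(a)\leq\II(a;b)+\II(a;c)+O(1)
$$
for a random triple $a=bc$. By (\ref{tri}), the supports of $b$ and $c$ cover
that of $a$. The difficulty is that one must also specify how $\bar a$ is split
between them, and this may cost about $w$ bits. We pay this cost only on a
random sample of $\bar a$ which is just large enough to identify $a$. Sparsity
then produces a gain which exceeds the cost.

The first lemma prepares the splitting. After a bounded loss of probability,
every point is either almost frozen or is separated from most other points by a
few independent splittings.

\begin{lem}\label{freeze}
For every $0<\xi<1$ there are an integer $t\geq1$ and $\theta>0$ with the
following property. Let $X$ be a set with $|X|\leq w$, and let $\nu$ be a
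probability measure on the subsets of $X$. Then there are a family $\mathcal Y$
of subsets with $\nu(\mathcal Y)\geq\theta$ and a set $X^{\circ}\subset X$ such
that:
\begin{enumerate}
\item $|(y\triangle y')\cap X^{\circ}|\leq\xi w$ for all $y,y'\in\mathcal Y$;
\item with probability at least $1/2$, the partition of $X\setminus X^{\circ}$
generated by $t$ independent samples from $\nu(\,\cdot\,|\mathcal Y)$ has no
part with more than $\xi w$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $t$ with $\exp(-\xi t/4)\leq\xi^{2}/4$. We shrink $\mathcal Y$ and
enlarge $X^{\circ}$ step by step, keeping a set $y^{\circ}\subset X^{\circ}$
such that
\begin{equation}\label{inv}
|(y\cap X^{\circ})\triangle y^{\circ}|\leq\xi|X^{\circ}|/2,\qquad
y\in\mathcal Y .
\end{equation}
This implies (1). At the start $\mathcal Y$ contains all subsets and
$X^{\circ}=y^{\circ}=\emptyset$.

Suppose that (2) fails. For $i,i'\in X\setminus X^{\circ}$ let $\rho(i,i')$ be
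the probability, under $\nu(\,\cdot\,|\mathcal Y)$, that $y$ contains exactly
one of $i,i'$. Counting the ordered pairs which lie in a common part gives
$$
\sum_{i,i'}(1-\rho(i,i'))^{t}\geq\xi^{2}w^{2}/2 .
$$
So for some $i$ the sum over $i'$ is at least $\xi^{2}w/2$. By the choice of
$t$, the set $X'=\{i'\in X\setminus X^{\circ}:\rho(i,i')\leq\xi/4\}$ has at
least $\xi^{2}w/4$ elements.

By Markov's inequality, with probability at least $1/2$ the set $y$ separates at
most $\xi|X'|/2$ points of $X'$ from $i$. Intersect this event with one of the
events $i\in y$, $i\notin y$, so that the intersection has probability at least
$1/4$, and take the intersection as the new $\mathcal Y$. Add $X'$ to
$X^{\circ}$, and in the case $i\in y$ also to $y^{\circ}$. Then (\ref{inv}) is
preserved. There are at most $4/\xi^{2}$ steps, so $\theta=4^{-4/\xi^{2}}$ is
admissible.
\end{proof}

Now we describe the random sample. We will have finitely many finite-valued
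random variables, called the \textit{basic} variables. Independently of them,
let $T_{1},T_{2},\dots$ be independent random subsets of $\Sigma$, each of which
contains every element independently with probability $1/w$. Put
$$
T^{(m)}=T_{1}\cup\dots\cup T_{m},\qquad T^{(0)}=\emptyset .
$$
Stopping times refer to the filtration whose $m$-th term is generated by the
basic variables and $T_{1},\dots,T_{m}$.

The second lemma says that a small sample identifies $a$. Its proof is modelled
on the pruning argument for list decoding \cite{KRSW} and on the encoding
arguments for spread families \cite{ALWZ}, \cite{R}.

\begin{lem}\label{prune}
Let $B\geq2$, and let $\FF_{w}$ be $(\delta,B+2,L)$-sparse. Let $a\in\FF_{w}$,
$Z$ and $P\subset\bar a$ be basic variables. Let $R_{0}\subset\Sigma$ be a
function of $Z$, and assume that almost surely
$$
|R_{0}|\leq2w,\qquad|\bar a\setminus(R_{0}\cup P)|\leq\delta w/2 .
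$$
Then there is a stopping time $N$ with
$$
\EE N\leq\frac{4\,\HH(a|Z)}{\delta\log B}
$$
such that $a$ belongs to a list of at most $L$ characters which is determined by
$Z$ and $P\cap T^{(N)}$.
\end{lem}

\begin{proof}
Let $\mu$ be the conditional law of $a$ given the value of $Z$. For
$Y\subset\Sigma$ put $\pi(Y)=\mu\{a':\ Y\subset\bar a'\}$, and if $\pi(Y)>0$ put
$$
R(Y)=R_{0}\cup\{s\in\Sigma:\ \pi(Y\cup\{s\})\geq\pi(Y)/B\}.
$$
All supports have at most $w$ elements, so
$\sum_{s}\pi(Y\cup\{s\})\leq w\pi(Y)$. Therefore $|R(Y)|\leq(B+2)w$.

Let $Y_{m}=P\cap T^{(m)}$. Since $Y_{m}\subset\bar a$, we have
$\pi(Y_{m})\geq\mu(a)>0$. Let $N$ be the first $m\geq0$ for which
$|\bar a\setminus R(Y_{m})|\leq\delta w$. Sparsity, applied to $R(Y_{N})$, gives
the required list.

If $m<N$, then $|P\setminus R(Y_{m})|\geq\delta w/2$. Given the past, $T_{m+1}$
meets this set with probability at least $1-\exp(-\delta/2)\geq\delta/4$. When
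it does, $\pi(Y_{m+1})\leq\pi(Y_{m})/B$. This can happen at most
$\log(1/\mu(a))/\log B$ times. Taking expectations we get
$(\delta/4)\,\EE N\leq\HH(a|Z)/\log B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prod}]
Take $t$ and $\theta$ from Lemma \ref{freeze} with $\xi=\delta/4$. We put
$Q=B+2$, where $B\geq2$ will be chosen at the end. Throughout the proof the
constants in $O(\cdot)$ depend only on $\delta$, and in particular not on $B$.
We write $\ell=\log L$.

\medskip
\textit{Step 1. Reduction to entropy.}
Assume that the three functions have norm one and that the sum $A$ in
(\ref{trilin}) is positive. Give a triple $a=bc$ the weight
$F_{1}(a)F_{2}(b)F_{3}(c)$. For each $a$ of positive total weight, apply Lemma
\ref{freeze} to $X=\bar a$ and to the law of $y=\bar a\cap\bar b$ which these
weights define. This gives $\mathcal Y_{a}$ and $X_{a}^{\circ}$. Keep only the
triples with $\bar a\cap\bar b\in\mathcal Y_{a}$. Their total weight $A'$ is at
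least $\theta A$.

Let $(a,b,c)$ be a random kept triple, chosen with probability proportional to
its weight. Then
$$
\log A'=\HH(a,b,c)+\EE\log F_{1}(a)+\EE\log F_{2}(b)+\EE\log F_{3}(c).
$$
Gibbs' inequality gives $\EE\log F_{1}(a)^{2}\leq-\HH(a)$, and similarly for $b$
and $c$. Also $\HH(a,b,c)=\HH(a,b)=\HH(a,c)$. Hence
\begin{equation}\label{D}
2\log A'\leq-D,\qquad\text{where}\quad D=\II(a;b)+\II(a;c)-\HH(a).
\end{equation}
It is enough to prove that $D\geq-2\ell-O(1)$.

\medskip
\textit{Step 2. Independent splittings.}
Given $a$, let $(b_{i},c_{i})$, $0\leq i\leq t+1$, be independent copies of
$(b,c)$, and put $y_{i}=\bar a\cap\bar b_{i}$. For $i\geq1$ define
$$
Z_{i}=(c_{0},b_{i}),\qquad M_{i}=y_{0}\setminus y_{i}.
$$
By (\ref{tri}),
\begin{equation}\label{cover}
M_{i}\subset\bar b_{0}\cap\bar c_{i},\qquad
\bar a\setminus M_{i}\subset\bar c_{0}\cup\bar b_{i}.
\end{equation}
Thus $M_{i}$ contains the part of $\bar a$ which is missed by the pair
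$(c_{0},b_{i})$, and it is covered twice by the pair $(b_{0},c_{i})$. The numbers
$$
h=\HH(a|Z_{i}),\qquad J=\II(b_{0};c_{i})=\II(c_{0};b_{i})
$$
do not depend on $i$. Conditional independence gives
$\II(a;c_{0})+\II(a;b_{i})=\II(a;Z_{i})+J$, that is,
\begin{equation}\label{Jh}
D=J-h .
\end{equation}

The sets $y_{2},\dots,y_{t+1}$ cut $M_{1}$ into $2^{t}$ cells $P_{\alpha}$, some
of which may be empty. Here $\alpha=(\alpha_{2},\dots,\alpha_{t+1})$ belongs to
$\{0,1\}^{t}$, and $\alpha_{i}=1$ means that the cell lies in $y_{i}$.

Given $a$, the event of Lemma \ref{freeze}(2) for $y_{2},\dots,y_{t+1}$ has
probability at least $1/2$. Using an extra coin, define a variable
$\zeta\in\{0,1\}$, conditionally independent of $(b_{0},b_{1})$ given $a$, such
that $\zeta=1$ implies this event and $\Pr(\zeta=1|a)=1/2$. Then $\zeta$ is
independent of $(a,b_{0},b_{1})$, and hence of $(a,Z_{1})$. By Lemma
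\ref{freeze}(1) we have $|M_{1}\cap X_{a}^{\circ}|\leq\xi w$. Consequently
\begin{equation}\label{cells}
\zeta=1\quad\Longrightarrow\quad|P_{\alpha}|\leq\delta w/2\ \text{ for all }\alpha .
\end{equation}
The variables introduced so far are the basic ones.

\medskip
\textit{Step 3. The sample and its cost.}
For $1\leq i\leq t+1$ apply Lemma \ref{prune} with $Z=Z_{i}$, $P=M_{i}$ and
$R_{0}=\bar c_{0}\cup\bar b_{i}$. This is allowed by (\ref{cover}), and it gives
a stopping time $N_{i}$.

For each $\alpha$ apply the lemma also to the probability measure conditioned on
$\zeta=1$, with $Z=Z_{1}$, $P=M_{1}\setminus P_{\alpha}$ and
$R_{0}=\bar c_{0}\cup\bar b_{1}$. This is allowed by (\ref{cells}), and the
conditional entropy of $a$ given $Z_{1}$ is still $h$. Call the resulting
stopping time $N_{\alpha}'$, and set it equal to $0$ when $\zeta=0$.

Let $N$ be the maximum of all these stopping times, and let $\tau=1+\EE N$. Then
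\begin{equation}\label{tau}
\tau\leq1+O(h/\log B).
\end{equation}

From now on all entropies and informations are conditioned on the sequence
$T_{1},T_{2},\dots$. This does not change $h$ or $J$. A nonnegative integer
random variable has entropy at most one plus its mean, so each of our stopping
times has entropy at most $\tau$.

Let $X\subset\Sigma$ be a function of the basic variables with $|X|\leq w$. The
event $N\geq m$ and the set $X$ are jointly independent of $T_{m}$. Therefore
$$
\EE|X\cap T^{(N)}|\leq\sum_{m\geq1}\EE\big[1_{\{N\geq m\}}|X\cap T_{m}|\big]
\leq\EE N .
$$
We obtain the following \textit{cost estimate}: a labelling of the elements of
$X\cap T^{(N)}$ by at most $2^{t}+1$ labels has entropy $O(\tau)$ given
$X\cap T^{(N)}$, and also given $X$. In the second case one first specifies $N$.

\medskip
\textit{Step 4. A lower bound for $D$.}
Put
$$
W_{i}=M_{i}\cap T^{(N)},\qquad\sigma=\max_{1\leq i\leq t+1}\II(W_{i};Z_{i}).
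$$
By (\ref{cover}), $W_{i}$ is a subset both of $\bar b_{0}\cap T^{(N)}$ and of
$\bar c_{i}\cap T^{(N)}$. The cost estimate gives
$$
\HH(W_{i})\leq\II(b_{0};c_{i})+\HH(W_{i}|b_{0})+\HH(W_{i}|c_{i})\leq J+O(\tau).
$$
On the other hand, $W_{i}$ and $N_{i}$ determine $M_{i}\cap T^{(N_{i})}$. By
Lemma \ref{prune},
\begin{equation}\label{decode}
\HH(a|Z_{i},W_{i})\leq\tau+\ell ,
\end{equation}
and so $\HH(W_{i}|Z_{i})\geq h-\tau-\ell$. Subtracting and using (\ref{Jh}) we
get
\begin{equation}\label{gain}
\sigma\leq D+\ell+O(\tau).
\end{equation}
It remains to show that the gain $\sigma$ is at least a fixed proportion of $h$,
up to errors of the same kind.

\medskip
\textit{Step 5. The sampled cells are nearly independent.}
Let $Y_{\alpha}=P_{\alpha}\cap T^{(N)}$. Write $Y$ for the family of all
$Y_{\alpha}$, and $Y_{-\alpha}$ for this family with $Y_{\alpha}$ omitted. Since
$Y$ is a labelling of $W_{1}$,
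\begin{equation}\label{YZ}
\II(Y;Z_{1})\leq\sigma+O(\tau).
\end{equation}

Fix $2\leq i\leq t+1$, and split $Y$ into two families $Y^{i,0}$ and $Y^{i,1}$
according to the value of $\alpha_{i}$. The sets of $Y^{i,0}$ lie in
$(y_{0}\setminus y_{i})\cap T^{(N)}=W_{i}$. The sets of $Y^{i,1}$ lie in
$\bar b_{i}\cap T^{(N)}$, and $b_{i}$ is a part of $Z_{i}$. By the cost estimate,
$$
\II(Y^{i,0};Y^{i,1})\leq
\II(W_{i};Z_{i})+\HH(Y^{i,0}|W_{i})+\HH(Y^{i,1}|Z_{i})\leq\sigma+O(\tau).
$$

For $E\subset\{0,1\}^{t}$ let $\psi(E)$ be the mutual information between the
members of $Y$ indexed by $E$ and the remaining members. The function $\psi$ is
nonnegative, symmetric under complementation, and submodular. In particular
$\psi(E\cap E')\leq\psi(E)+\psi(E')$. A single point $\alpha$ is the
intersection of $t$ coordinate half-cubes, so
\begin{equation}\label{indep}
\II(Y_{\alpha};Y_{-\alpha})=O(\sigma+\tau).
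\end{equation}

\medskip
\textit{Step 6. Each sampled cell is nearly determined by the others.}
Denote by $\HH'$ and $\II'$ entropy and information conditioned on $\zeta=1$.
Since $\zeta$ is a fair bit independent of the sets $T_{m}$, any random
variables $X_{1},X_{2}$ satisfy
$$
\HH'(X_{1}|X_{2})\leq2\HH(X_{1}|X_{2}),\qquad
\II'(X_{1};X_{2})\leq2\II(X_{1};X_{2})+2 .
$$
The family $Y_{-\alpha}$ and the time $N_{\alpha}'$ determine
$(M_{1}\setminus P_{\alpha})\cap T^{(N_{\alpha}')}$. Thus Lemma \ref{prune}
gives $\HH'(a|Z_{1},Y_{-\alpha})\leq\ell+2\tau$. The cost estimate with
$X=\bar a$ gives $\HH'(Y_{\alpha}|a)=O(\tau)$. Therefore
$$
\HH'(Y_{\alpha}|Z_{1},Y_{-\alpha})=O(\tau+\ell).
$$
Together with (\ref{YZ}) and (\ref{indep}) this yields
$$
\HH'(Y_{\alpha})\leq\II'(Y_{\alpha};Y_{-\alpha})+\II'(Y;Z_{1})
+\HH'(Y_{\alpha}|Z_{1},Y_{-\alpha})=O(\sigma+\tau+\ell).
$$
Sum over the $2^{t}$ cells. Since $Y$ determines $W_{1}$, and $\zeta$ is
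independent of $(a,Z_{1})$, the inequality (\ref{decode}) gives
\begin{equation}\label{h}
h=\HH'(a|Z_{1})\leq\sum_{\alpha}\HH'(Y_{\alpha})+\HH'(a|Z_{1},Y)
=O(\sigma+\tau+\ell).
\end{equation}

\medskip
\textit{Step 7. Conclusion.}
By (\ref{h}), (\ref{gain}) and (\ref{tau}) there are positive constants
$C_{1},C_{2},C_{3}$, depending only on $\delta$, such that
$$
h\leq C_{1}\big(D+2\ell+C_{2}\tau\big)\leq
C_{1}\big(D+2\ell+C_{2}\big)+\frac{C_{1}C_{2}C_{3}}{\log B}\,h .
$$
Choose $B$ with $\log B\geq C_{1}C_{2}C_{3}$. Since $0\leq h<\infty$, it follows
that $D\geq-2\ell-C_{2}$. By (\ref{D}) we conclude that
$A\leq\theta^{-1}2^{C_{2}/2}L$.
\end{proof}

\section{Nikolskii, Plancherel-Polya and Poincare inequalities}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an integer $k$ with $2k\geq p$. Put $\delta=4/(kq^{2}C)\leq1$, take
$Q=Q(\delta)$ from Theorem \ref{prod}, and let $j_{0}$ be an integer greater than
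$Q/\delta$. For $j\geq j_{0}$ set
$$
w=\frac{kq^{2}C}{8}\cdot\frac{d\,e_{j}(G)}{j},\qquad\text{so that}\qquad
2j\delta w=d\,e_{j}(G).
$$
By (\ref{band}) and (\ref{weight}), every character in $PW_{\omega}(G)$ satisfies
$|\bar a|\leq w/k$. If $w<1$, this space consists of constants and the claim is
trivial.

Let $w\geq1$. Since $Q<j\delta$, Lemma \ref{sparse} shows that $\FF_{w}$ is
$(\delta,Q,q^{j-1})$-sparse. Put $K=\max(1,K_{0}q^{j-1})$. If the spectra of
$f$, $g$ and $fg$ all lie in $\FF_{w}$, then
\begin{equation}\label{alg}
\|fg\|_{2}\leq K\|f\|_{2}\|g\|_{2}.
\end{equation}
Indeed, apply Theorem \ref{prod} with $F_{1},F_{2},F_{3}$ equal to the moduli of
the Fourier coefficients of $fg$, $f$ and $g$. The left side of (\ref{trilin}) is
then at least $\|fg\|_{2}^{2}$.

Now let $f\in PW_{\omega}(G)$. By (\ref{tri}), the spectra of
$f,f^{2},\dots,f^{k}$ lie in $\FF_{w}$. Repeated use of (\ref{alg}) gives
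$\|f^{k}\|_{2}\leq K^{k-1}\|f\|_{2}^{k}$. Hence
$\|f\|_{p}\leq\|f\|_{2k}\leq K\|f\|_{2}$.
\end{proof}

The next proof uses only the inequality (\ref{nik}) with $p=4$.

\begin{proof}[Proof of Theorem \ref{samp}]
Let $\mu=|S|/|V|$, so that $K^{2}\mu^{1/2}\leq\eta$. For $f\in PW_{\omega}(G)$
the Cauchy-Schwarz inequality gives
\begin{equation}\label{conc}
\|1_{S}f\|_{2}^{2}\leq\mu^{1/2}\|f\|_{4}^{2}\leq\eta\|f\|_{2}^{2}.
\end{equation}
This is (1).

Let $\Pi$ be the orthogonal projection onto $PW_{\omega}(G)$. By (\ref{conc})
the operator $1_{S}\Pi$ has norm at most $\eta^{1/2}$, and so does its adjoint.
Thus $\|\Pi\varphi\|^{2}\leq\eta\|\varphi\|^{2}$ for $\varphi\in L_{2}(S)$, and
$$
\langle\LL\varphi,\varphi\rangle\geq\omega\|\varphi-\Pi\varphi\|^{2}
\geq(1-\eta)\,\omega\|\varphi\|^{2}.
$$
This is (2).

On $PW_{\omega}(G)$ the frame operator $\Phi=\Pi1_{U}\Pi$ satisfies
$(1-\eta)I\leq\Phi\leq I$. The functions $\Theta_{u}=\Phi^{-1}\Pi1_{\{u\}}$ form
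the dual frame, and $f=\Phi^{-1}\Pi1_{U}f=\sum_{u\in U}f(u)\Theta_{u}$. This is
(3). The Neumann series for $\Phi^{-1}$ converges at the rate $\eta$.

Finally, let $0\neq\varphi\in PW_{\omega}(G)$. From
$\|\varphi\|_{2}\leq\|\varphi\|_{1}^{1/3}\|\varphi\|_{4}^{2/3}$ we get
$\|\varphi\|_{2}\leq K^{2}\|\varphi\|_{1}$. Hence
$$
\|1_{S}\varphi\|_{1}\leq\mu^{1/2}\|\varphi\|_{2}\leq\eta\|\varphi\|_{1}
<\tfrac12\|\varphi\|_{1}.
$$
Since $g-f$ is supported in $S$,
$$
\|g-f-\varphi\|_{1}\geq\|g-f\|_{1}-\|1_{S}\varphi\|_{1}+\|1_{U}\varphi\|_{1}
>\|g-f\|_{1}.
$$
This is (4).
\end{proof}

\section{Random Cayley graphs of $\mathbb{Z}_{2}^{m}$}

Let $\beta(x)=-x\log x-(1-x)\log(1-x)$. We use the standard estimate
$$
\sum_{i\leq xn}\binom ni\leq2^{n\beta(x)},\qquad0<x\leq1/2,
$$
in which equality holds up to a factor $2^{o(n)}$ for fixed $x$. By concavity,
$\beta(ix)\leq i\beta(x)$ for integers $i\geq1$ with $ix\leq1$.

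\begin{proof}[Proof of Theorem \ref{rand}]
Apply Theorem \ref{main} with $q=2$, with $4C$ in place of $C$, and with
$j=j_{0}$. This fixes $j$ and $K$. Define $\kappa\in(0,1/2)$ by
$\beta(\kappa)=2r/3$. As $r\to0$ we have $\kappa\to0$,
$\beta(\kappa)/\kappa\to\infty$ and $\beta(2\kappa)/\beta(\kappa)\to2$. So we can
choose $r_{0}<1/2$ such that for $r<r_{0}$
\begin{equation}\label{par}
j\kappa<r/3,\qquad\beta(2\kappa)\geq5r/4 .
\end{equation}
Let $s_{1},\dots,s_{n}$ be the random generators. With probability $1-o(1)$ they
are distinct and nonzero.

Let $1\leq i\leq j$. There are at most $2^{mi}$ subgroups of index $2^{i}$, and a
given generator lies in a given one with probability $2^{-i}$. The probability
that one of these subgroups contains all but at most $i\kappa n$ of the
generators is therefore at most
$$
2^{mi}\,2^{n\beta(i\kappa)}\,2^{-i(1-i\kappa)n}
\leq2^{in(\beta(\kappa)+i\kappa-r)}=2^{in(i\kappa-r/3)},
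$$
where we used $m\leq(1-r)n$. By (\ref{par}) this tends to zero. Every subgroup of
index at least $2^{i}$ lies in one of index $2^{i}$. Hence with probability
$1-o(1)$
$$
e_{1}(G)>\kappa,\qquad e_{j}(G)>j\kappa .
$$
The first inequality says that $|\bar a|>\kappa n$ for every nontrivial character
$a$. So $G$ is connected and $\lambda_{1}(G)>2\kappa$.

Let $X$ be the number of nontrivial characters with $|\bar a|\leq2\kappa n$. For
a nontrivial $a$ the vector $(a(s_{1}),\dots,a(s_{n}))$ is uniformly distributed
in $\{\pm1\}^{n}$, and these vectors are pairwise independent. Thus
$$
\EE X=2^{n(\beta(2\kappa)-r+o(1))}\geq2^{n(r/4-o(1))},\qquad
\operatorname{Var}X\leq\EE X .
$$
By Chebyshev's inequality, $X\geq2^{rm/5}=|V|^{r/5}$ with probability $1-o(1)$.
These characters have $\lambda_{a}\leq4\kappa$, which proves (2) and completes
the proof of (1).

Finally $C\lambda_{1}(G)\leq4C\kappa\leq4C\,e_{j}(G)/j$, and Theorem \ref{main}
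gives (3).
\end{proof}

\section{Applications to eigenvalue counting}

To move the band of Theorem \ref{rand} up to $1-\varepsilon$, we replace the
generators by their sums.

\begin{proof}[Proof of Corollary \ref{count}]
Choose $C\geq1$ with $\exp(-C\varepsilon/8)\leq\varepsilon/2$. Take $K$ and
$r_{0}$ from Theorem \ref{rand}, and fix $r<r_{0}$ so small that
$\kappa\leq\varepsilon/32$. Then there is an odd integer $k$ with
$$
\frac{\varepsilon}{16\kappa}\leq k\leq\frac{\varepsilon}{8\kappa}.
$$
The probability that some nonempty set of at most $2k$ generators has sum zero is
at most $2kn^{2k}2^{-m}=o(1)$. So for large $m$ we can fix generators for which
this does not happen and for which the graph $G_{0}$ they define satisfies
Theorem \ref{rand}.

The $\binom nk$ sums of $k$ distinct generators are then distinct and nonzero.
Let $G$ be the simple Cayley graph which they define. Let $\lambda_{a}$ and
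$\lambda_{a}'$ be the eigenvalues of a character $a$ on $G_{0}$ and on $G$.
Comparing sampling with and without replacement we get
$$
\big|\lambda_{a}'-\big(1-(1-\lambda_{a})^{k}\big)\big|\leq k^{2}/n .
$$
Since $k$ is odd, the function $1-(1-\lambda)^{k}$ is increasing. For large $m$
this has three consequences.
\begin{enumerate}
\item If $a$ is nontrivial, then $\lambda_{a}>2\kappa$ and so $\lambda_{a}'>0$.
Hence $G$ is connected.
\item If $\lambda_{a}\leq4\kappa$, then
$\lambda_{a}'\leq4\kappa k+k^{2}/n\leq\varepsilon$. Hence
$\dim PW_{\varepsilon}(G)\geq|V|^{r/5}$.
\item If $\lambda_{a}>C\lambda_{1}(G_{0})>2C\kappa$, then
$\lambda_{a}'\geq1-\exp(-2C\kappa k)-k^{2}/n>1-\varepsilon$. Hence
$PW_{1-\varepsilon}(G)\subset PW_{C\lambda_{1}(G_{0})}(G_{0})$, and (\ref{nik})
holds on $PW_{1-\varepsilon}(G)$.
\end{enumerate}
Since $p\geq4$, the proof of Theorem \ref{samp}(2) applies with
$\omega=1-\varepsilon$ and $\eta=\varepsilon$. It gives the Poincare inequality
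with $\delta=\varepsilon^{2}K^{-4}$.
\end{proof}

\end{document}
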